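# Priorities in Cyclic Networks: Deadlock-Free Shortest-Path Routing Needs Polynomially Many Buffers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many buffers per node a network needs in order to route packets along shortest paths without deadlock. It is known that no constant number suffices in general. We prove that the answer is $n^{\Theta(1)}$: there are unweighted, undirected $n$-node networks of maximum degree three on which every deadlock-free shortest-path routing algorithm, adaptive or not, needs $n^{\Omega(1)}$ buffers at some node. The proof counts *priorities*, which order the buffers and resemble those that type systems use to certify deadlock freedom of cyclic process networks. We build a nested system of unique shortest paths and bound the number of priorities it needs by a quantity exponential in the nesting depth. The same networks show that exact distance-preserving DAG projections need polynomial width, whereas approximate ones of width $n^{o(1)}$ always exist.

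## 1. Introduction

In a lossless network, a packet keeps its place in a buffer until the next buffer on its way has room. Packets can therefore wait for each other in a cycle. The classical remedy gives each node several buffers and restricts how packets move between them [MS80, DS87]. Depending on the setting, these buffers are called queues, buffer classes or virtual channels. They are a scarce hardware resource, so one wants few of them. One also wants packets to follow shortest paths. This paper shows that, in general networks, the two wishes are incompatible.

**Deadlock-Free Routing.** Let $\mathrm{buf}(n)$ be the least number of buffers per node that allows deadlock-free shortest-path routing on every unweighted $n$-node network. Particular topologies need very few: three are necessary and sufficient for cycles and tori [CG92]. Cypher [Cyp95] proved that $\mathrm{buf}(n)$ is unbounded. Štefankovič [Šte00] proved an $\Omega(\log n/\log\log n)$ lower bound for the restricted class of algorithms built from acyclic orientations. A standard sampling argument gives $\mathrm{buf}(n)=O(\sqrt{n\log n})$. We know of no published lower bound that excludes a polylogarithmic number of buffers.

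The same quantity has recently appeared in graph algorithms. Haeupler, Jiang and Saranurak [HJS26] reduce distance problems on directed graphs to the acyclic case by means of *DAG projections*. With $n^{o(1)}$ copies of each vertex, their projections preserve distances up to a factor $1+1/\mathrm{polylog}\,n$. It is natural to ask whether the approximation can be removed. An exact projection with $w$ copies of each vertex would give a deadlock-free shortest-path routing algorithm with $w$ buffers per node.

**Priorities and Lifts.** The ordering of buffers in routing resembles the treatment of asynchronous, cyclic process networks by van den Heuvel and Pérez [HP24], which builds on [Kob06, Pad14, DG18]. Each communication has a priority, and priorities increase strictly along blocking dependencies. When a recursive process goes around its cycle again, its priorities are *lifted* above those already used, so that all communications remain in one global order.

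We borrow these terms for orderings of buffers. For routing, priorities are necessary for deadlock freedom as well as sufficient, and each priority used at a node occupies a buffer there. So it is enough to build a network whose shortest paths force many lifts. There are two difficulties. Paths that form cycles tend to create shortcuts for each other. Also, the lifts forced by different cycles can usually be shared. We overcome the first difficulty with a recursive family of potentials, and the second with a concave cost bound that applies to every subset of the paths.

**Contributions.** Put $\xi=10^{-10}$. We make no attempt to optimize this constant.

1. We construct a nested system of unique shortest paths (Theorem 4.5) that needs exponentially many priorities per vertex in the nesting depth (Theorem 5.1).
2. We deduce that $\mathrm{buf}(n)\ge n^{\xi}$ for all large $n$, and hence $\mathrm{buf}(n)=n^{\Theta(1)}$. The bound holds for maximum degree three, for buffers of any finite capacity, and even if packets may take $n^{1/4}$ extra hops (Theorem 6.3).
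3. We deduce that exact DAG projections can require width $n^{\xi}$ on unweighted graphs, and $n^{1+\xi}$ vertices on weighted graphs with $O(n)$ edges (Corollary 6.4).

**Organization.** Section 2 gives two examples. Section 3 defines routing algorithms and relates them to priorities. Section 4 constructs the path system, and Section 5 bounds the number of priorities it needs. Section 6 translates the system into networks of degree three and derives the main results. Section 7 covers related work, and Section 8 concludes. Throughout, $[m]=\{0,\dots,m-1\}$.

## 2. Motivating Examples

Informally, we give each vertex a set of priorities. A packet picks one priority at each vertex it visits, and its picks must increase strictly.

### 2.1 A Ring

Consider the cycle on $[n]$ and all its clockwise paths. One priority per vertex is not enough, because it would have to increase all the way around. Two are enough. Give $v$ the priority $v$ and the lifted priority $v+n$, and let a packet switch to lifted priorities when it passes from $n-1$ to $0$.

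One might hope that a product of $k$ rings forces $2^k$ priorities. It does not: as recalled above, three buffers per node suffice on tori. Many cycles can share the same lifts.

### 2.2 Three Directions in the Plane

Consider straight paths in $\mathbb Z^2$ with the step vectors
$$e_{+1}=(1,4),\qquad e_{-1}=(1,-4),\qquad e_0=(-1,0).$$
For suitable edge lengths, these are unique shortest paths. For any two of the directions, a single linear function serves as a priority. No function serves all three, because $e_{+1}+e_{-1}+2e_0=0$.

Our construction replaces each point of this picture by a copy of the previous construction. A path that crosses a copy is displaced slightly, and the displacements accumulate. This drift is what prevents shortcuts. It also means that the cycles above return to the same *copy*, but usually not to the same vertex. We will show that such approximate cycles still force lifts.

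## 3. Routing Algorithms and Priority Schemes

A *network* is a finite, connected, undirected graph with positive integer edge lengths. It is *unweighted* if all lengths are 1, and *subcubic* if all degrees are at most three.

### 3.1 The Routing Model

**Definition 3.1 (Routing Algorithm).** A *routing algorithm* on a network consists of:

- a finite set of *buffers*, each located at a vertex and having a finite positive capacity;
- a set of packet *states*, some of them *final*, where each state $q$ has a buffer $\beta(q)$;
- for each ordered pair $s\ne t$ of vertices, a nonempty set of *initial* states whose buffers are at $s$;
- a relation $q\to q'$ between states whose buffers are distinct and located at equal or adjacent vertices.

An *itinerary* for $(s,t)$ is a sequence $q_0\to\dots\to q_r$ from an initial state for $(s,t)$ to a final state. Its *trace* is the walk through the locations of its buffers, with consecutive repetitions removed. We require the trace to end at $t$. The algorithm has *detour at most $a$* if every such trace has length at most $\mathrm{dist}(s,t)+a$. Shortest-path routing is the case $a=0$.

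A state may record arbitrary header information, including the packet's entire history. A state may have several successors, so adaptive routing is allowed.

**Definition 3.2 (Deadlock Freedom).** A *configuration* is a multiset of states that respects the capacities. A packet may be *injected* in an initial state whose buffer has room. It may *move* from $q$ to $q'$ if $q\to q'$ and $\beta(q')$ has room. It may be *delivered*, and so removed, if its state is final.

A *deadlock* is a nonempty configuration in which no packet can move or be delivered. An algorithm is *deadlock-free* if no deadlock is reachable from the empty configuration.

### 3.2 Soundness and Completeness of Priorities

**Definition 3.3 (Priority Scheme).** A *scheme* $\Pi$ assigns a finite set $\Pi(v)\subseteq\mathbb Z$ of priorities to each vertex $v$. Its *width* is $\max_v|\Pi(v)|$, and its *size* is $|\Pi|=\sum_v|\Pi(v)|$.

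The scheme *admits* a sequence $v_0,\dots,v_r$ of vertices if there are $\pi_0<\dots<\pi_r$ with $\pi_i\in\Pi(v_i)$. It has *detour at most $a$* if, for all $s\neq t$, it admits an $s$–$t$ walk of length at most $\mathrm{dist}(s,t)+a$.

A scheme that admits a sequence also admits its subsequences. The first part of the next theorem is the classical buffer-ordering argument [MS80]. The second is a variant of a result of Cypher and Gravano [CG92]. We prove both for the model above.

**Theorem 3.4.**

1. If $\Pi$ has detour at most $a$, then some deadlock-free algorithm with detour at most $a$ has $|\Pi(v)|$ buffers at each vertex $v$.
2. If a deadlock-free algorithm has detour at most $a$, then some scheme with detour at most $a$ has, at each vertex, as many priorities as the algorithm has buffers.

*Proof.* (1) Use one buffer for each pair $(v,\pi)$ with $\pi\in\Pi(v)$. Route each packet along a fixed admitted walk with fixed increasing priorities. In a nonempty configuration, a packet of largest priority is either final or has an empty next buffer.

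(2) We list the buffers one at a time. Suppose that $\beta_1,\dots,\beta_j$ have been listed. Give $\beta_i$ the rank $i$, and give unlisted buffers the rank $\infty$.

Call a state $q$ *safe* if some sequence $q=q_0\to\dots\to q_r$, with $r\ge0$, ends in a final state and has strictly decreasing ranks. Call $q$ *exposed* if it is reachable from an initial state by a sequence in which all states before $q$ are unsafe. Listing another buffer keeps safe states safe, and so creates no new exposed states. We maintain the invariant that *every exposed state with a listed buffer is safe*.

It suffices to find an unlisted buffer that has no unsafe exposed state, since this buffer can be listed next. Suppose that unlisted buffers remain and that each of them, $\beta$, has an unsafe exposed state $q_\beta$. Choose $q_\beta$, and a sequence of unsafe states leading to it from an initial state, so that the length $h(\beta)$ of this sequence is least possible. The earlier states of the sequence are unsafe and exposed. Hence their buffers are unlisted and have smaller values of $h$.

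Process the unlisted buffers in order of nonincreasing $h$. Fill each $\beta$ with packets in state $q_\beta$, sending them one at a time along the chosen sequence. This is possible because the earlier buffers of the sequence are still empty. In the resulting configuration, no state is final, since final states are safe. Every successor $q'$ of $q_\beta$ is exposed. If $\beta(q')$ were listed, then $q'$ would be safe, and so would $q_\beta$. Thus $\beta(q')$ is unlisted and full. We have reached a deadlock, a contradiction.

Once all buffers are listed, every initial state is safe. Give $\beta_i$ the priority $-i$, and let $\Pi(v)$ consist of the priorities of the buffers at $v$. For every pair, $\Pi$ admits the trace of some itinerary. ∎

The proof is unchanged if buffers are FIFO queues. For comparison with our lower bound, we record the upper bound given by the sampling technique of [UY91].

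**Proposition 3.5.** Every $n$-vertex network has a scheme with detour $0$ and width $O(\sqrt{n\log n})$.

*Proof.* Fix a shortest path for each pair, and put $h=\lceil\sqrt{n\ln n}\,\rceil$. Sample $\lceil 2(n/h)\ln n\rceil$ vertices independently and uniformly. A given path with more than $h$ vertices is missed with probability at most $n^{-2}$. So some sample $A$ meets all such fixed paths.

Give $v$ the priorities $1,\dots,h$, and $\pm\mathrm{dist}(x,v)$ for all $x\in A$. Short paths use the first kind. A shortest path through $x$ uses $-\mathrm{dist}(x,\cdot)$ up to $x$, and $+\mathrm{dist}(x,\cdot)$ afterwards. ∎

## 4. Blocks: A Nested System of Shortest Paths

Fix the constants
$$C=10^{600},\qquad M=10^7C.$$
We first define the paths, and then find edge lengths that make them shortest.

### 4.1 The Construction

**Definition 4.1 (Block).** A *block* consists of a finite set $V$ of vertices, a finite set $\Sigma$ of *modes*, and a positive integer *height* $H$, together with the following data for each mode $\sigma$:

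- an integer *drift* $d_\sigma$ with $|d_\sigma|\le H$;
- for each $y\in[H]$, a *route* $R(\sigma,y)$, which is a nonempty sequence of distinct vertices.

Routes of the same mode must be vertex-disjoint. A pair $(u,v)$ is a *$\sigma$-step* if $v$ immediately follows $u$ on a route of mode $\sigma$. When counting routes, we count their indices $(\sigma,y)$.

A *direction* is an element $c\in\{+1,-1,0\}$. For $t\in[C]$, put $\mathrm{col}_{\pm1}(t)=t$ and $\mathrm{col}_0(t)=C-1-t$. Each map $\mathrm{col}_c$ is its own inverse.

**Definition 4.2 (Successor).** The *successor* of a block has
$$V'=[C]\times\{-5C,\dots,M+5C-1\}\times V,\qquad \Sigma'=\{+1,-1,0\}\times\Sigma,$$
$$H'=MH,\qquad d'_{(c,\sigma)}=Cd_\sigma+68cCH .$$
The copy $\{(i,z)\}\times V$ of $V$ is the *window* in *column* $i$ and *row* $z$.

Given a mode $(c,\sigma)$ and $y\in[H']$, define $z_t$ and $y_t$ for $0\le t\le C$ by
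$$y+t(d_\sigma+4cH)=z_tH+y_t,\qquad y_t\in[H]. \tag{1}$$
The route $R'((c,\sigma),y)$ is the concatenation of $C$ *pieces*. For $t\in[C]$, piece $t$ is the copy of $R(\sigma,y_t)$ in the window $(\mathrm{col}_c(t),z_t)$. A step from one piece to the next is a *link*.

The successor is again a block. The rows $z_t$ are in range because $|d_\sigma+4cH|\le5H$. The drifts satisfy $|d'_{(c,\sigma)}|\le69CH\le H'$. For a fixed mode and a fixed $t$, different values of $y$ give different pairs $(z_t,y_t)$, so routes of the same mode are disjoint.

Let $\mathcal B_0$ have one vertex, one mode, height $1$ and drift $0$. Let $\mathcal B_{k+1}$ be the successor of $\mathcal B_k$. Then $\mathcal B_k$ has $3^k$ modes and $(3M)^k$ routes, and its vertex set $V_k$ has size
$$|V_k|=\big(C(M+10C)\big)^k .$$

### 4.2 Routes Are Unique Shortest Paths

We certify the routes of each mode by a potential on the vertices. The induction needs a second condition, which anticipates the links added at the next level.

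**Definition 4.3 (Potentials).** A *system of potentials bounded by $B$* consists of a function $\varphi_\sigma:V\to\mathbb Z$ and integers $p_\sigma,\kappa_\sigma$ for each mode $\sigma$. All their values have absolute value at most $B$. Writing $\Delta_\sigma(u,v)=\varphi_\sigma(v)-\varphi_\sigma(u)$, we require two conditions.

**(P1)** For every $\sigma$-step $(u,v)$ and every mode $\rho$,
$$-\Delta_\sigma(u,v)<\Delta_\rho(u,v)\le\Delta_\sigma(u,v).$$
If equality holds on the right and $u$ lies on a route of mode $\rho$, then $(u,v)$ is a $\rho$-step.

**(P2)** For $\sigma\in\Sigma$ and $y\in[H]$, write $y+d_\sigma=\zeta H+y^+$ with $y^+\in[H]$. We call $\zeta\in\{-1,0,1\}$ the *carry* of $(\sigma,y)$. Put
$$g_\rho(\sigma,y)=\varphi_\rho\big(\mathrm{first}\,R(\sigma,y^+)\big)-\varphi_\rho\big(\mathrm{last}\,R(\sigma,y)\big)+p_\rho\zeta+\kappa_\rho .$$
Then $g_\rho(\sigma,y)<g_\sigma(\sigma,y)$ for every $\rho\ne\sigma$.

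Taking $\rho=\sigma$ in (P1) shows that $\Delta_\sigma$ is positive on $\sigma$-steps.

**Lemma 4.4.** If a block has a system of potentials bounded by an integer $B\ge1$, then its successor has one bounded by $28MB$.

*Proof.* Put $\Lambda=13B$. Let $f_{\pm1}=16$ and $f_0=-20$, and put $F_c(i,z)=f_ci+2cz$. Define
$$
\begin{aligned}
\varphi'_{(c,\sigma)}(i,z,v)&=\Lambda F_c(i,z)+\varphi_\sigma(v)+p_\sigma\big(z-4c\,\mathrm{col}_c(i)\big)+\kappa_\sigma\,\mathrm{col}_c(i),\\
p'_{(c,\sigma)}&=M(2c\Lambda+p_\sigma),\\
\kappa'_{(c,\sigma)}&=C\kappa_\sigma-68cCp_\sigma-64c^2C\Lambda .
\end{aligned}
$$
Their absolute values are at most $(27M+401C)B$, $27MB$ and $901CB$, respectively. All three are at most $28MB$.

Fix a route $R'((c,\sigma),y)$, with $z_t,y_t$ as in (1), and a second mode $(b,\rho)$. For $t\in[C]$, let $\zeta_t$ be the carry of $(\sigma,y_t)$. Then $y_{t+1}=y_t^+$ and $z_{t+1}-z_t=4c+\zeta_t$. Put
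$$A_t=\varphi_\rho\big(\mathrm{first}\,R(\sigma,y_{t+1})\big)-\varphi_\rho\big(\mathrm{last}\,R(\sigma,y_t)\big),$$
so that $|A_t|\le2B$.

*(P1) for steps inside a piece.* Within a window, $\varphi'_{(b,\rho)}$ differs from $\varphi_\rho$ by a constant. So the inequalities are inherited. If the copy of $u$ lies on a route of mode $(b,\rho)$, then that route contains the copy of the whole $\rho$-route through $u$. So the equality clause is inherited too.

*(P1) for links.* Consider the link from piece $t$ to piece $t+1$. Let $\Delta F_b$ and $s_b\in\{\pm1\}$ be the increments of $F_b$ and $\mathrm{col}_b$ along it. The increment of $\varphi'_{(b,\rho)}$ is
$$\Lambda\,\Delta F_b+E,\qquad E=A_t+p_\rho(4c+\zeta_t-4bs_b)+\kappa_\rho s_b,\qquad |E|\le12B .$$
The values of $\Delta F_b$ are as follows.

- If $c=\pm1$, then $\Delta F_c=24+2c\zeta_t$, $\ \Delta F_{-c}=8-2c\zeta_t$ and $\Delta F_0=-20$.
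- If $c=0$, then $\Delta F_0=20$ and $\Delta F_{\pm1}=-16\pm2\zeta_t$.

In both cases $\Delta F_c\ge20$, and $\Delta F_c-|\Delta F_b|\ge2$ for $b\ne c$.

Suppose that $b\neq c$. Since $2\Lambda>24B$, the increment for $(c,\sigma)$ strictly exceeds the absolute value of the increment for $(b,\rho)$.

Suppose that $b=c$. Then $s_b=1$ and $E=g_\rho(\sigma,y_t)$. The increment is at least $20\Lambda-12B>0$. By (P2), it is uniquely maximized at $\rho=\sigma$. This proves (P1).

*(P2).* By (1),
$$y+d'_{(c,\sigma)}=(z_C+64cC)H+y_C .$$
Let $\zeta'$ be the carry of $((c,\sigma),y)$, and let $z^+$ be the row in which the route $R'((c,\sigma),y^+)$ starts. That route begins with a copy of $R(\sigma,y_C)$, and
$$\zeta'M+z^+-z_{C-1}=D,\qquad\text{where } D=\zeta_{C-1}+4c+64cC .$$
We pass from column $\mathrm{col}_c(C-1)$ to column $\mathrm{col}_c(0)$. Let $I$ and $S_b$ be the resulting increments of the column and of $\mathrm{col}_b$. Both are $\pm(C-1)$, and $S_c=-(C-1)$. The potential $\varphi'_{(b,\rho)}$ is affine in the row, with slope $p'_{(b,\rho)}/M$. Hence
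$$g'_{(b,\rho)}((c,\sigma),y)=\Lambda\big[f_bI+2bD-64b^2C\big]+\big[A_{C-1}+p_\rho(D-4bS_b-68bC)+\kappa_\rho(S_b+C)\big].$$

If $b=c$, the second bracket equals $g_\rho(\sigma,y_{C-1})$, and the first does not depend on $\rho$. So the maximum among these modes is attained only at $\rho=\sigma$.

For arbitrary $b$, the second bracket has absolute value at most $(138C+2)B\le11C\Lambda$. The first bracket equals
$$64C\big(c^2-(b-c)^2\big)+f_bI+2b(\zeta_{C-1}+4c),$$
and the sum of its last two terms has absolute value at most $20C$. Therefore $g'_{(b,\rho)}((c,\sigma),y)$ is within $31C\Lambda$ of $64C\Lambda\,(c^2-(b-c)^2)$. Since $64>2\cdot31$, every mode with $b\ne c$ gives a strictly smaller value than $(c,\sigma)$. ∎

Let $G_k$ be the undirected graph on $V_k$ with an edge $\{u,v\}$ for each step $(u,v)$ of $\mathcal B_k$. It need not be connected.

**Theorem 4.5 (Unique Shortest Paths).** There are integer edge lengths $1\le w\le2(28M)^k$ on $G_k$ under which every route of $\mathcal B_k$ is the unique shortest walk between its endpoints. Moreover, no edge is a step in both directions.

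*Proof.* The zero potentials satisfy Definition 4.3 for $\mathcal B_0$, with $B=1$. By Lemma 4.4, $\mathcal B_k$ has potentials bounded by $(28M)^k$. Put $w(\{u,v\})=\max_\rho|\Delta_\rho(u,v)|$.

By (P1), a $\sigma$-step $(u,v)$ has $w=\Delta_\sigma(u,v)>0$, and $\Delta_\rho(v,u)<w$ for every $\rho$. In particular, $(v,u)$ is not a step.

Let $R$ be a route of mode $\rho$ from $s$ to $t$. Its length is $\varphi_\rho(t)-\varphi_\rho(s)$. Every $s$–$t$ walk has at least this length. Equality requires $\Delta_\rho(u,v)=w(\{u,v\})$ for every edge $(u,v)$ of the walk. Such a pair $(u,v)$ is a step of some mode, by the previous paragraph. If $u$ lies on $R$, then it is a $\rho$-step by (P1). Routes of mode $\rho$ are disjoint, so $v$ is the next vertex of $R$. By induction along the walk, the walk is $R$. ∎

## 5. The Cost of Priorities

**Theorem 5.1 (Priority Lower Bound).** Every scheme on $V_k$ that admits all routes of $\mathcal B_k$ has size at least $e^{6\cdot10^{-6}k}\,|V_k|$.

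The induction concerns all subsets of the routes. Put
$$\gamma=10^{-4},\qquad \eta=\gamma/\ln C .$$
Call a block *$\lambda$-costly* if every scheme that admits $N$ of its routes has size at least $\lambda N^{1-\eta}$, for every $N$.

**Proposition 5.2.** The successor of a $\lambda$-costly block is $\lambda'$-costly, where $\lambda'=(1+1.1\gamma)\lambda C/3$.

Here is the idea. A set of $N$ routes has $NC$ pieces, and at most three pieces use the same copy of an inner route. This explains the factor $C/3$. If many such triples are incomplete, or use separated ranges of priorities, we gain directly. Otherwise, the approximate cycles of Section 2.2 force the pieces apart into many small groups, and we gain from the concavity of $N^{1-\eta}$.

Throughout Sections 5.1–5.3, fix a $\lambda$-costly block and a set $X$ of $N\ge1$ routes of its successor. Fix a scheme $\Pi$ that admits them, and fix increasing priorities along each route of $X$. We use the constants
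$$\varepsilon=10^{-6},\quad \delta=\tfrac1{4000},\quad L=\tfrac{\delta C}{2},\quad \ell=C^{2/3},\quad T=C^{5/4}.$$
The numbers $\varepsilon C$, $L$ and $\ell$ are integers, and $\ell\le L$. Moreover,
$$\frac{T}{\varepsilon\ell^2}=10^{-44}<\delta,\qquad \frac{4\ell CT}{L^3}<10^{-37}<\delta. \tag{2}$$

### 5.1 Sites, Slabs and Cells

**Sites.** A *site* is a triple $Q=(\sigma,i,y)\in\Sigma\times\mathbb Z\times\mathbb Z$. Its *window* is $(i,\lfloor y/H\rfloor)$. If this window exists in the successor, the site stands for the copy of $R(\sigma,y\bmod H)$ in it.

For $x=(x_+,x_-,x_0)\in\mathbb Z^3$, put
$$Q+x=\big(\sigma,\ i+x_++x_--x_0,\ y+(x_++x_-+x_0)d_\sigma+4H(x_+-x_-)\big).$$
This is an action of $\mathbb Z^3$ on sites. Write $e_{+1},e_{-1},e_0$ for the three unit vectors.

By (1), a route of direction $c$ visits sites $Q,Q+e_c,\dots,Q+(C-1)e_c$, in this order. These are exactly the sites of the line $Q+\mathbb Ze_c$ whose column lies in $[C]$. Different routes of direction $c$ lie on different lines. Let $U_c$ be the set of sites visited by routes in $X$ of direction $c$. Then $\sum_c|U_c|=NC$.

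The next lemma says that the only way to return to a window is to move forwards, or backwards, in all three directions.

**Lemma 5.3 (Approximate Cycles).** Suppose that $Q$ and $Q+x$ have the same window and that $x_0\ge0$. Then $x_+,x_-\ge x_0/4$. If $x_0=0$, then $x=0$.

*Proof.* Equality of columns gives $x_++x_-=x_0$. Equality of rows then gives $|2x_0d_\sigma+4H(x_+-x_-)|<H$. Since $|d_\sigma|\le H$, we get $4|x_+-x_-|<2x_0+1$. By integrality, $|x_+-x_-|\le x_0/2$. Both claims follow. ∎

**Slabs.** A *visit* is a route of $X$ together with one of its sites. There are $NC$ visits. The *span* of a visit is the closed interval from the first to the last priority on the corresponding piece. The spans along one route are disjoint and increasing.

Sort the visits by their first priority, breaking ties arbitrarily. The *thresholds* are the first priorities of the visits in positions $N/\varepsilon,\,2N/\varepsilon,\,\dots,\,NC$. There are at most $\varepsilon C$ of them. The *slabs* are the open intervals into which the thresholds divide $\mathbb R$, ordered from left to right.

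A visit is *cut* if its span contains a threshold. Otherwise it *lies in* the slab that contains its span. Each threshold cuts at most one visit per route. Hence:

- at most $\varepsilon NC$ visits are cut;
- at most $N/\varepsilon$ visits lie in any one slab.

**Cells.** A *cell* is a pair of a window and a slab. An *occurrence* is a pair of a site and a slab such that some visit to the site lies in the slab. It belongs to the cell formed by the site's window and that slab.

Let $m_K$ be the number of occurrences in the cell $K$, and let $m=\sum_Km_K$. Then $m\le NC$. Also $m_K\le N$, since a route visits each column once. Call $K$ *heavy* if $m_K>N/T$, and *light* otherwise. There are at most $CT$ heavy cells. Let $m_{\rm light}$ be the number of occurrences in light cells.

Restrict $\Pi$ to the vertices and priorities of a cell $K$. The result admits $m_K$ different routes of the inner block. Different cells use disjoint sets of vertex–priority pairs. Since $T^\eta=e^{1.25\gamma}\ge1+1.25\gamma$, we obtain
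$$|\Pi|\ \ge\ \lambda\sum_Km_K^{1-\eta}\ \ge\ \lambda N^{-\eta}\big(m+1.25\gamma\,m_{\rm light}\big). \tag{3}$$

**Synchronized Sites.** A site $Q$ is *synchronized* if it has three visits and all three lie in the same slab, which we denote by $\tau(Q)$. Let $\Gamma$ be the set of synchronized sites, so that $\Gamma\subseteq U_c$ for each $c$. Define $\theta$ by
$$\theta NC=NC-3|\Gamma|=\sum_c|U_c\setminus\Gamma| .$$
At least $(\theta-\varepsilon)NC$ uncut visits are to sites outside $\Gamma$. An occurrence at such a site accounts for at most two visits. Therefore
$$m\ \ge\ |\Gamma|+\frac{(\theta-\varepsilon)NC}{2}\ =\ \frac{NC}{3}\Big(1+\frac\theta2-\frac{3\varepsilon}2\Big). \tag{4}$$
Two synchronized sites on the same line are visited by a common route of $X$. This gives
$$Q,\ Q+te_c\in\Gamma\ \text{ and }\ t\ge0\quad\Longrightarrow\quad\tau(Q)\le\tau(Q+te_c). \tag{5}$$

### 5.2 Approximate Cycles Force Lifts

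In this subsection we assume that $\theta\le\delta$, and we put $\mu=\delta NC$. Thus $|U_c\setminus\Gamma|\le\mu$ for each $c$, and $2LN=\mu$. We first extend (5) from single lines to combinations of all three directions.

**Lemma 5.4 (Monotonicity).** There is a set $\Gamma^*\subseteq\Gamma$ with $|\Gamma\setminus\Gamma^*|\le16\mu$ that has the following properties.

1. If $Q,Q+x\in\Gamma^*$, where $0\le x_+,x_-\le L$ and $x_0\ge0$, then $\tau(Q)\le\tau(Q+x)$.
2. If all coordinates of $x$ have absolute value at most $L$, then at most $54\mu$ sites $Q\in\Gamma^*$ have $Q+x\notin\Gamma^*$.

*Proof.* Let $A\subseteq\Gamma$. Call $Q\in A$ *$c$-dense in $A$* if, for each sign and each $0\le t\le L$, more than half of the sites $Q\pm se_c$ with $0\le s\le t$ belong to $A$.

We claim that at most $2(|U_c\setminus A|+\mu)$ sites of $A$ are not $c$-dense. This is the covering argument behind the one-dimensional maximal inequality. Extend each route in $X$ of direction $c$ by $L$ sites at both ends. The extended routes contain at most $|U_c\setminus A|+\mu$ sites outside $A$.

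Consider the sites that fail the condition for the sign $+$. On each route, take the first such site and an interval witnessing its failure. Then take the first failing site beyond that interval, and continue. The chosen intervals are disjoint and cover all failing sites. Each contains at least as many sites outside $A$ as inside $A$. So at most $|U_c\setminus A|+\mu$ sites fail for this sign. The other sign is symmetric, which proves the claim.

Let $\Gamma_1$ consist of the sites that are $(-1)$-dense in $\Gamma$. Let $\Gamma^*$ consist of the sites that are $(+1)$-dense in $\Gamma_1$. The claim gives $|\Gamma\setminus\Gamma_1|\le4\mu$, and then $|\Gamma_1\setminus\Gamma^*|\le12\mu$.

(1) Among the integers $0\le s\le x_+$, more than half satisfy $Q+(s,0,0)\in\Gamma_1$. More than half also satisfy $Q+(s,x_-,x_0)\in\Gamma_1$. Choose $s$ satisfying both. In the same way, the $(-1)$-density of these two sites gives $0\le s'\le x_-$ such that $Q+(s,s',0)$ and $Q+(s,s',x_0)$ belong to $\Gamma$. Now apply (5) along the sequence
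$$Q,\quad Q+(s,0,0),\quad Q+(s,s',0),\quad Q+(s,s',x_0),\quad Q+(s,x_-,x_0),\quad Q+x .$$

(2) First let $x=te_c$ with $|t|\le L$. If $Q\in\Gamma^*$ and $Q+x\notin\Gamma^*$, then $Q+x$ lies in $U_c\setminus\Gamma^*$ or beyond an end of the route of direction $c$ through $Q$. These cases cover at most $17\mu$ and $LN\le\mu$ sites, respectively. A general $x$ is the sum of three such vectors. Translations are injective, so the losses add up to at most $3\cdot18\mu$. ∎

**Lemma 5.5 (Most Occurrences Are Light).** If $\theta\le\delta$, then $m_{\rm light}\ge0.9\cdot NC/3$.

*Proof.* The *cell of* a site $Q\in\Gamma^*$ is formed by its window and $\tau(Q)$. Call $Q\in\Gamma^*$ *unlifted* if there is a vector $x$ with
$$\ell\le x_+,x_-\le L,\qquad x_0\ge0,\qquad Q+x\in\Gamma^*,\qquad\tau(Q+x)=\tau(Q).$$
Otherwise call $Q$ *lifted*. Among the sites of $\Gamma^*$ whose cell is heavy, let $Y_1$ be the unlifted ones and $Y_2$ the lifted ones. We show that both sets are small.

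*Unlifted sites: one slab spreads over many windows.* Count the pairs $(Q,s)$ with $Q\in Y_1$ and $s=(s_+,s_-)\in[\ell]^2$ such that $P=Q+(s_+,s_-,0)$ belongs to $\Gamma^*$. By Lemma 5.4(2), there are at least $\ell^2(|Y_1|-54\mu)$ such pairs.

Let $x$ witness that $Q$ is unlifted. Two applications of Lemma 5.4(1) give
$$\tau(Q)\le\tau(P)\le\tau(Q+x)=\tau(Q).$$
For a fixed $P$, different values of $s$ give sites $Q$ in different windows, by Lemma 5.3 with $x_0=0$. So the number of pairs that yield $P$ is at most the number of heavy cells with slab $\tau(P)$. Each slab equals $\tau(P)$ for at most $N/\varepsilon$ sites $P$. Hence there are at most $(N/\varepsilon)\,CT$ pairs in all. By (2),
$$|Y_1|\le54\mu+NC\cdot\frac{T}{\varepsilon\ell^2}\le55\mu .$$

*Lifted sites: one window spreads over many slabs.* Count the pairs $(P,x)$ with $P\in\Gamma^*$, $x\in[L]^3$ and $P+x\in Y_2$. By Lemma 5.4(2), applied to $-x$, there are at least $L^3(|Y_2|-54\mu)$ such pairs.

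Fix $P$ and a heavy cell $K$. Suppose that $x,x'\in[L]^3$ both give sites of $Y_2$ with cell $K$, and that $x'_0\ge x_0$. Apply Lemma 5.3 to $x'-x$. If $x'_0=x_0$, then $x'=x$. If $x'_0-x_0\ge4\ell$, then the first two coordinates of $x'-x$ lie between $\ell$ and $L$. In that case $P+x$ would be unlifted, a contradiction.

So the last coordinates of these vectors are distinct and differ by less than $4\ell$. There are therefore at most $4\ell$ vectors for each $P$ and $K$, and at most $NC\cdot CT\cdot4\ell$ pairs in all. By (2),
$$|Y_2|\le54\mu+NC\cdot\frac{4\ell CT}{L^3}\le55\mu .$$

Every site of $\Gamma^*\setminus(Y_1\cup Y_2)$ gives an occurrence in a light cell. Hence
$$m_{\rm light}\ \ge\ |\Gamma|-126\mu\ \ge\ \frac{NC}3(1-379\delta)\ \ge\ 0.9\cdot\frac{NC}{3}. \qquad ∎$$

### 5.3 Completing the Induction

*Proof of Proposition 5.2.* We have $\delta/2=1.25\gamma$ and $3\varepsilon/2=0.015\gamma$. If $\theta>\delta$, then (4) gives
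$$m\ge(1+1.235\gamma)\,NC/3 .$$
If $\theta\le\delta$, then (4) and Lemma 5.5 give
$$m+1.25\gamma\,m_{\rm light}\ge(1-0.015\gamma+1.125\gamma)\,NC/3 .$$
In both cases, (3) yields $|\Pi|\ge(1+1.1\gamma)(\lambda C/3)\,N^{1-\eta}$. ∎

*Proof of Theorem 5.1.* The block $\mathcal B_0$ is $1$-costly. By Proposition 5.2, $\mathcal B_k$ is $((1+1.1\gamma)C/3)^k$-costly. It has $(3M)^k$ routes. So a scheme that admits them all has size at least $r^k|V_k|$, where
$$r=\frac{(1+1.1\gamma)(C/3)(3M)^{1-\eta}}{C(M+10C)}=\frac{(1+1.1\gamma)\,(3M)^{-\eta}}{1+10^{-6}} .$$
We have $\ln(1+1.1\gamma)\ge1.09\gamma$ and $\ln(1+10^{-6})\le0.01\gamma$. Since $3M\le10^{608}$, we also have $\eta\ln(3M)\le1.02\gamma$. Thus $\ln r\ge0.06\gamma=6\cdot10^{-6}$. ∎

## 6. A Faithful Translation into Subcubic Networks

We now turn $G_k$ into a connected network of degree three. The translation must reflect routes: every nearly shortest walk between suitable endpoints has to reproduce a route of $\mathcal B_k$.

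### 6.1 The Translation

By Theorem 4.5, each edge of $G_k$ has a unique orientation as a step. Each mode contributes at most one incoming and one outgoing step at a vertex. So in-degrees and out-degrees are at most $3^k$. Put $n_k=3^{k+1}|V_k|$.

**Definition 6.1 (The Network $\widehat G_k$).** Replace each $v\in V_k$ by a path $P_v$ with unit edge lengths. It consists of $3^k$ *entry* vertices, then $3^k$ *core* vertices $v^0,\dots,v^{3^k-1}$, and then $3^k$ *exit* vertices.

For each edge of $G_k$, oriented as the step $(u,v)$, join an exit vertex of $P_u$ to an entry vertex of $P_v$. Give this edge the length $2n_k\,w(\{u,v\})$. Use each entry and exit vertex at most once.

Finally, chain the connected components together by unit-length bridges. Each bridge joins the last vertex of some $P_u$ in one component to the first vertex of some $P_v$ in the next.

The network $\widehat G_k$ is subcubic and has $n_k$ vertices. Its core vertices have degree two. Since $(28M)^k\le n_k$, its edge lengths are at most $4n_k^2$. Subdividing all edges into unit edges gives an unweighted subcubic network with at most $7n_k^3$ vertices.

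**Lemma 6.2 (Faithfulness).** Let $\Pi$ be a scheme with detour at most $n_k$ on $\widehat G_k$. Then the average of $|\Pi(x)|$ over the core vertices $x$ is at least $e^{6\cdot10^{-6}k}$. The same holds after subdividing the edges and attaching a pendant path.

*Proof.* Let $R=(v_0,\dots,v_r)$ be a route. Let $s$ be the first vertex of $P_{v_0}$, and let $t$ be the last vertex of $P_{v_r}$. Following $R$ shows that $\mathrm{dist}(s,t)<2n_kw(R)+n_k$. So $\Pi$ admits an $s$–$t$ walk of length less than $2n_k(w(R)+1)$.

Erase the loops of this walk. The resulting simple path is still admitted. It uses none of the added bridges and no edge of the pendant path. Contracting each $P_v$ turns it into a $v_0$–$v_r$ walk in $G_k$, whose integer length is at most $w(R)$. By Theorem 4.5, this walk is $R$.

The path therefore crosses each $P_{v_i}$ from an entry vertex to an exit vertex. For every $j$, it contains $v_0^j,\dots,v_r^j$ as a subsequence. Hence, for every $j$, the scheme $v\mapsto\Pi(v^j)$ on $V_k$ admits all routes. Apply Theorem 5.1 and average over $j$. ∎

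### 6.2 Lower Bounds for Routing and DAG Projections

**Theorem 6.3 (Polynomially Many Buffers).** Let $\xi=10^{-10}$.

1. For every sufficiently large $n$, there is an unweighted subcubic network on $n$ vertices on which every deadlock-free routing algorithm with detour at most $n^{1/4}$ has at least $n^\xi$ buffers at some vertex.
2. For infinitely many $n$, there is a subcubic network on $n$ vertices, with edge lengths at most $4n^2$, on which every deadlock-free shortest-path routing algorithm has at least $n^{1+\xi}$ buffers in total.

In particular, $n^{\xi}\le\mathrm{buf}(n)\le O(\sqrt{n\log n})$ for all large $n$.

*Proof.* By Theorem 3.4(2), it suffices to bound the width and size of schemes. We have $n_k=3\,(3C(M+10C))^k$ and $\ln(3C(M+10C))<2781$.

(1) Take the largest $k$ with $7n_k^3\le n$. Subdivide $\widehat G_k$, and attach a pendant path at a core vertex to reach exactly $n$ vertices. We have $n<7n_{k+1}^3=O(n_k^3)$. So, for large $n$, we have $n^{1/4}\le n_k$ and $\ln n\le8343k+O(1)$. By Lemma 6.2, the width is at least $e^{6\cdot10^{-6}k}$, which exceeds $n^\xi$ for large $n$.

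(2) Take $\widehat G_k$ itself. One third of its vertices are core vertices. By Lemma 6.2, the size is at least $n_ke^{6\cdot10^{-6}k}/3$, which exceeds $n_k^{1+\xi}$ for large $k$.

The upper bound follows from Proposition 3.5 and Theorem 3.4(1). ∎

Consider a router of degree three with $\nu$ virtual channels per incoming link, one injection queue and one delivery queue. It has at most $3\nu+2$ buffers. So Theorem 6.3 also gives a polynomial lower bound on the number of virtual channels, already for single-flit messages.

A *DAG projection* onto a graph $G$ is a directed acyclic graph whose vertices are copies of vertices of $G$, and whose arcs are copies of edges of $G$ with the same lengths (cf. [HJS26]). We may also allow zero-length arcs between copies of one vertex. Its *width* is the largest number of copies of a vertex. It is *exact* if, for all $s\neq t$, some copy of $s$ reaches some copy of $t$ by a path of length $\mathrm{dist}(s,t)$.

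**Corollary 6.4 (Exact DAG Projections).** Every exact DAG projection onto a network of Theorem 6.3(1) has width at least $n^\xi$. Every exact DAG projection onto a network of Theorem 6.3(2) has at least $n^{1+\xi}$ vertices and $n^{1+\xi}/2$ arcs, although the network has at most $3n/2$ edges.

*Proof.* Delete isolated copies, and number the remaining ones in topological order. Let $\Pi(v)$ be the set of numbers of the copies of $v$. This scheme has detour $0$. Apply Theorems 3.4(1) and 6.3. The bound on arcs follows because every remaining copy is incident to an arc. ∎

## 7. Related Work

**Priorities for Deadlock Freedom.** Priority annotations on channel types were developed by Kobayashi [Kob06] and Padovani [Pad14]. Dardha and Gay [DG18] brought them to session types based on linear logic. Van den Heuvel and Pérez [HP24] add asynchrony and recursion with lifted priorities, and transfer deadlock freedom to a functional language through a translation that reflects reductions. These works use priorities to prove that deadlock is absent. Lemma 5.5 is a quantitative counterpart of the need for lifts: when three directions share their priorities, either one range of priorities spreads widely or returns to a window occur at higher priorities.

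**Buffers and Virtual Channels.** Ordering buffers or channels to prevent deadlock is older than these type systems [MS80, DS87]. Cypher and Gravano [CG92] show that a deadlock-free adaptive algorithm can be restricted to a deadlock-free oblivious one, and use this for their bound on cycles and tori. Theorem 3.4(2) has the same role here. Štefankovič's networks [Šte00] admit shortest-path routing with a constant number of buffers, so his bound concerns one design technique only. Awerbuch, Kutten and Peleg [AKP94] obtain few buffers in general networks by accepting longer routes.

| Work | Networks | Algorithms covered | Lower bound per node |
|---|---|---|---|
| [CG92] | cycles and tori | adaptive | $3$ (tight) |
| [Cyp95] | worst case | general | not constant |
| [Šte00] | worst case | acyclic orientations | $\Omega(\log n/\log\log n)$ |
| **This paper** | worst case, degree three | adaptive | $n^{\Omega(1)}$ |

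*Table 1: Lower bounds for deadlock-free shortest-path routing.*

**Acyclic Representations of Distances.** Assadi, Hoppenworth and Wein [AHW25] prove polynomial lower bounds for *DAG covers*, where each pair must be served within a single DAG of a collection. Such bounds do not carry over to projections, in which a path may change copies as it goes. For example, covering a directed $n$-cycle takes $n$ acyclic subgraphs, while Section 2.1 gives a projection of width two. Eppstein [Epp23] bounds the length of non-adaptive relaxation sequences when the edge weights are unknown. In our setting the weights are known, and only the endpoints vary. Corollary 6.4 shows that the approximation in the distance projections of [HJS26] cannot be removed, whatever the construction time.

**Systems of Unique Shortest Paths.** The use of convexity to make straight lattice paths uniquely shortest is familiar from Hesse [Hes03] and from Coppersmith and Elkin [CE06]. Replacing the vertices of one path system by copies of another resembles the obstacle product used by Abboud and Bodwin [AB17]. The drift and the carries in Definition 4.2 let us iterate such a replacement with only constant-factor growth per level. This is what makes the bound of Theorem 5.1 polynomial in the size of the network.

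## 8. Closing Remarks

Deadlock-free shortest-path routing needs $n^{\Theta(1)}$ buffers per node in the worst case, and exact DAG projections need polynomial width. Both results come from counting the priorities that a nested system of cyclic routes forces at each vertex.

We have determined the polynomial order of growth, but not its exponent. Our constant $\xi$ is very small, and the upper bound has exponent $1/2$. The result also concerns the model of Section 3.1, in which a permitted move depends only on the packet's state and on room in the next buffer. It does not cover controllers that inspect other buffers, exchange blocked packets, or drop packets. Finally, our construction makes no attempt to be planar, and we do not know whether planar networks can require polynomially many buffers.

## References

- **[AB17]** A. Abboud and G. Bodwin. The 4/3 additive spanner exponent is tight. *Journal of the ACM*, 2017.
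- **[AHW25]** S. Assadi, G. Hoppenworth and N. Wein. Covering approximate shortest paths with DAGs. *STOC*, 2025.
- **[AKP94]** B. Awerbuch, S. Kutten and D. Peleg. On buffer-economical store-and-forward deadlock prevention. *IEEE Transactions on Communications*, 1994.
- **[CE06]** D. Coppersmith and M. Elkin. Sparse sourcewise and pairwise distance preservers. *SIAM Journal on Discrete Mathematics*, 2006.
- **[CG92]** R. Cypher and L. Gravano. Requirements for deadlock-free, adaptive packet routing. *PODC*, 1992.
- **[Cyp95]** R. Cypher. Minimal, deadlock-free routing in hypercubic and arbitrary networks. *IEEE Symposium on Parallel and Distributed Processing*, 1995.
- **[DG18]** O. Dardha and S. J. Gay. A new linear logic for deadlock-free session-typed processes. *FoSSaCS*, 2018.
- **[DS87]** W. J. Dally and C. L. Seitz. Deadlock-free message routing in multiprocessor interconnection networks. *IEEE Transactions on Computers*, 1987.
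- **[Epp23]** D. Eppstein. Lower bounds for non-adaptive shortest path relaxation. arXiv:2305.09230, 2023.
- **[Hes03]** W. Hesse. Directed graphs requiring large numbers of shortcuts. *SODA*, 2003.
- **[HJS26]** B. Haeupler, Y. Jiang and T. Saranurak. DAG projections: reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.
- **[HP24]** B. van den Heuvel and J. A. Pérez. Asynchronous session-based concurrency: deadlock freedom in cyclic process networks. *Logical Methods in Computer Science* 20(4), 2024.
- **[Kob06]** N. Kobayashi. A new type system for deadlock-free processes. *CONCUR*, 2006.
- **[MS80]** P. M. Merlin and P. J. Schweitzer. Deadlock avoidance in store-and-forward networks I: store-and-forward deadlock. *IEEE Transactions on Communications*, 1980.
- **[Pad14]** L. Padovani. Deadlock and lock freedom in the linear π-calculus. *CSL-LICS*, 2014.
- **[Šte00]** D. Štefankovič. Acyclic orientations do not lead to optimal deadlock-free packet routing algorithms. *Information Processing Letters*, 2000.
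- **[UY91]** J. D. Ullman and M. Yannakakis. High-probability parallel transitive-closure algorithms. *SIAM Journal on Computing*, 1991.
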